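\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bs}{\backslash}
\newcommand{\Gb}{\overline{\Gamma}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lm}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\title[Hecke operators on noncongruence quotients]{A square-root law for Hecke operators on noncongruence arithmetic quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The bounds of Clozel, Oh and Ullmo \cite{COU} for Hecke operators concern congruence subgroups. We extend them to all arithmetic subgroups: on functions of mean zero, the norm of a Hecke operator is at most the square root of its norm for the congruence closure. No constant is lost, and the bound survives twisting by arbitrary finite-dimensional unitary representations. Theta series show that the square root is optimal.
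\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\Gamma$ be an arithmetic lattice in a semisimple group $G$. When $\Gamma$ is a congruence subgroup, Clozel, Oh and Ullmo \cite{COU} showed that the norm of a Hecke operator on $L^2_0(\Gamma\bs G)$ decays like a power of its degree. The cases they left open follow from Clozel's theorem \cite{Cl}, see \cite{GMO}. These results rest on bounds towards the Ramanujan conjecture, and so on the congruence condition. For arbitrary $\Gamma$, Eskin and Oh \cite{EO} proved by means of unipotent flows that Hecke points still equidistribute, but their method gives neither a rate nor a bound on the operator norm. For subgroups of $SL_2(\Z)$, an argument of Serre and Thompson \cite{Th}, extended by Berger \cite{Be}, shows that $T_p$ factors through the congruence closure if $p$ avoids finitely many primes depending on $\Gamma$. It uses the congruence subgroup property of $SL_2(\Z[1/p])$, and it says nothing about the remaining primes.

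Our aim is to bound every Hecke operator on every arithmetic quotient, uniformly in the lattice. The bound requires no information on the congruence kernel.

\subsection*{Statement of the main results}

Let $k$ be a global field and $\GG$ an absolutely almost simple, simply connected $k$-group. Let $S$ be a finite set of places containing the archimedean ones, and put $G=\prod_{v\in S}\GG(k_v)$. We assume that $G$ is not compact and that none of its nonarchimedean factors is compact. For an arithmetic subgroup $\Gamma$, we write $\Gb$ for the smallest congruence subgroup containing it.

Let $\mathcal{C}$ be the group of those $g\in G$ whose conjugation action comes from a $k$-automorphism of $\GG$. It contains $\GG(k)$. For arithmetic subgroups $\Gamma_1,\Gamma_2$, each $g\in\mathcal{C}$ defines an averaging operator $T_g:L^2(\Gamma_1\bs G)\to L^2(\Gamma_2\bs G)$. If $\mu$ is a finitely supported probability measure on $\mathcal{C}$, let $N_\mu(\Gamma_1,\Gamma_2)$ be the norm of $\sum_g\mu(g)T_g$ on functions of mean zero. We abbreviate $N_{\delta_g}(\Gamma,\Gamma)$ to $N_g(\Gamma)$.

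\begin{thm}\label{main}
For all arithmetic subgroups $\Gamma_1,\Gamma_2$ and every $\mu$,
$$N_\mu(\Gb_1,\Gb_2)\ \le\ N_\mu(\Gamma_1,\Gamma_2)\ \le\ N_\mu(\Gb_1,\Gb_2)^{1/2}.$$
\end{thm}

We deduce this from a statement in which no arithmetic appears. It concerns Hecke operators twisted by unitary representations, which are defined in Section \ref{twist}.

\begin{thm}\label{twisted}
Let $G$ be a locally compact second countable group, and $H$ a closed subgroup all of whose finite-dimensional unitary representations are trivial. Let $T$ be a twisted Hecke operator attached to lattices $\Lambda_1,\Lambda_2$ of $G$, a measure $\mu$, and finite-dimensional unitary representations of $\Lambda_1$ and $\Lambda_2$. On the orthogonal complement of the $H$-fixed vectors,
$$\|T\|\le N_\mu(\Lambda_1,\Lambda_2)^{1/2}.$$
\end{thm}

Each known bound for congruence subgroups therefore gives one for all arithmetic subgroups. Put $\deg_\Gamma(g)=[\Gamma:\Gamma\cap g^{-1}\Gamma g]$.

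\begin{cor}\label{decay}
Let $k$ be a number field, $S$ its set of archimedean places, and $\Lambda$ a congruence subgroup. There are $C,\kappa>0$ such that the following holds for every arithmetic subgroup $\Gamma$ with $\Gb=\Lambda$ and every $g\in\GG(k)$.
\begin{enumerate}
\item $N_g(\Gamma)\le C\deg_\Lambda(g)^{-\kappa}$.
\item For $\varphi\in C_c^\infty(\Gamma\bs G)$ and $x\in\Gamma\bs G$,
$$T_g\varphi(x)=\int_{\Gamma\bs G}\varphi+O_{\Gamma,\varphi,x}\big(\deg_\Gamma(g)^{-\kappa}\big).$$
\end{enumerate}
\end{cor}

\begin{cor}\label{modular}
Let $p$ be a prime and $g_p=p^{-1/2}\diag(p,1)$. Every finite index subgroup $\Gamma$ of $SL_2(\Z)$ with $\Gb=SL_2(\Z)$ satisfies
$$N_{g_p}(\Gamma)\le\sqrt2\,p^{-25/128}.$$
\end{cor}

Finally, the loss of a square root cannot be avoided.

\begin{thm}\label{sharp}
Let $k=\Q(i)$, $\GG=Sp_{2n}$ and $G=Sp_{2n}(\C)$. There are an arithmetic subgroup $\Gamma$, of index $2$ in $\Gb$, and elements $g_m\in\GG(k)$ $(m\ge1)$ such that:
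\begin{enumerate}
\item $N_{g_m}(\Gamma)\ge5^{-m/2}$;
\item if $n\ge2$, then $N_{g_m}(\Gb)=O(m\,5^{-m})$.
\end{enumerate}
Hence the exponent $1/2$ in Theorem \ref{main} cannot be increased, even at the cost of a constant depending on $\Gamma$.
\end{thm}

\subsection*{Organisation of the paper}

Section \ref{background} fixes the notation and collects standard facts. In Section \ref{link} we rewrite a Hecke operator for $\Gamma$ as a twisted Hecke operator for $\Gb$. Section \ref{norms} contains the proofs of Theorem \ref{twisted}, of Theorem \ref{main} and of the corollaries. Theorem \ref{sharp} is proved in Section \ref{optimal}, with two routine verifications postponed to the appendices.

\subsection*{A few remarks}

\begin{rem}
The proof combines two known principles. First, many large eigenvalues of a signed or labelled graph give, after squaring an embedding, a large eigenvalue of the underlying graph. This comes from work on unique games by Arora, Khot, Kolla, Steurer, Tulsiani and Vishnoi \cite{AKKSTV} and by Barak, Raghavendra and Steurer \cite{BRS}. Second, a commuting group forces eigenvalues to have high multiplicity, as in Sarnak and Xue \cite{SX}. The bound is independent of the dimension of the twist because of a standard inequality between two notions of transition probability, see Raggio \cite{Ra}. We reprove it as Lemma \ref{matrix}. The groups in Theorem \ref{sharp} are of the kind found by Kubota \cite{Ku} and by Bass, Milnor and Serre \cite{BMS}.
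\end{rem}

\begin{rem}
Effective equidistribution of closed orbits \cite{EMV} is another route to statements such as Corollary \ref{decay}(2). It concerns smooth test functions on a fixed quotient, and does not bound operator norms. Conversely, our results do not improve the bounds for congruence subgroups, and they do not bound individual Fourier coefficients of noncongruence forms.
\end{rem}

\section{Background and complements}\label{background}

\subsection{General notation}

Topological groups are locally compact and second countable, and unitary representations are continuous. Inner products are linear in the first variable. For a linear map $A$ between finite-dimensional Hilbert spaces, $\|A\|$ is the operator norm and $\|A\|_2=(\tr A^*A)^{1/2}$. A \emph{contraction} is a map with $\|A\|\le1$. The symbol $\avg$ denotes the average over a finite set.

If $\Gamma$ is a lattice in $G$, then $\Gamma\bs G$ carries its unique $G$-invariant probability measure, and $L^2_0(\Gamma\bs G)$ is the space of functions of mean zero. For $\Sigma$ of finite index in $\Gamma$ we have
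\begin{equation}\label{unfold}
\int_{\Sigma\bs G}\varphi(x)\,dx=\int_{\Gamma\bs G}\avg_{\gamma\in\Sigma\bs\Gamma}\varphi(\gamma x)\,dx .
\end{equation}

\subsection{Hecke operators}

Let $\Gamma_1,\Gamma_2$ be lattices in $G$. We call $g\in G$ \emph{admissible} if $\Sigma_g=\Gamma_2\cap g^{-1}\Gamma_1g$ is a lattice. In that case we set
$$T_g\varphi(x)=\avg_{\gamma\in\Sigma_g\bs\Gamma_2}\varphi(g\gamma x)\qquad(\varphi\in L^2(\Gamma_1\bs G)).$$
By \eqref{unfold}, for $\psi\in L^2(\Gamma_2\bs G)$,
\begin{equation}\label{pairing}
\langle T_g\varphi,\psi\rangle=\int_{\Sigma_g\bs G}\varphi(gx)\overline{\psi(x)}\,dx .
\end{equation}
The maps $x\mapsto gx$ and $x\mapsto x$, from $\Sigma_g\bs G$ to $\Gamma_1\bs G$ and to $\Gamma_2\bs G$, are $G$-equivariant and so preserve the measures. Thus $T_g$ has norm $1$. It commutes with right translations, fixes the constants and preserves the integral.

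For a finitely supported probability measure $\mu$ on admissible elements, we put $T_\mu=\sum_g\mu(g)T_g$. The norm of $T_\mu$ on $L^2_0(\Gamma_1\bs G)$ is denoted $N_\mu(\Gamma_1,\Gamma_2)$.

\subsection{Twisted Hecke operators}\label{twist}

Let $\Lambda_1,\Lambda_2$ be lattices in $G$, and let $\rho_i$ be a unitary representation of $\Lambda_i$ on a space $V_i$ of finite dimension $d_i$. We write $\HH_i$ for the Hilbert space of measurable functions $f:G\to V_i$ such that
$$f(\lambda x)=\rho_i(\lambda)f(x)\quad(\lambda\in\Lambda_i),\qquad \|f\|^2=\int_{\Lambda_i\bs G}\|f(x)\|^2\,dx<\infty .$$
The group $G$ acts unitarily on $\HH_i$ by right translations.

Let $\mu$ be a finitely supported probability measure on elements admissible for $(\Lambda_1,\Lambda_2)$. For $g$ in its support, put $\Delta_g=\Lambda_2\cap g^{-1}\Lambda_1g$, and suppose given a contraction $\alpha_g:V_1\to V_2$ with
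\begin{equation}\label{equiv}
\alpha_g\,\rho_1(g\delta g^{-1})=\rho_2(\delta)\,\alpha_g\qquad(\delta\in\Delta_g).
\end{equation}
The \emph{twisted Hecke operator} attached to these data is the operator $T:\HH_1\to\HH_2$ defined by
\begin{equation}\label{defT}
\langle Tf,h\rangle=\sum_g\mu(g)\int_{\Delta_g\bs G}\langle\alpha_gf(gx),h(x)\rangle\,dx .
\end{equation}
The integrand is $\Delta_g$-invariant by \eqref{equiv}. The operator $T$ has norm at most $1$ and commutes with $G$.

\subsection{Complements on arithmetic groups}

\subsubsection{Notation}

Let $k,\GG,S,G$ be as in the introduction, and let $\A^S$ be the ring of adeles away from $S$. A \emph{congruence subgroup} is a group $\GG(k)\cap K$ with $K$ compact and open in $\GG(\A^S)$. An \emph{arithmetic subgroup} is a subgroup of $\GG(k)$ commensurable with a congruence subgroup. Arithmetic subgroups are lattices in $G$ \cite[Chapter I]{Ma}. Conjugation by an element of $\mathcal{C}$ preserves both classes of subgroups, so all elements of $\mathcal{C}$ are admissible.

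Write $G=G^+\times G^c$, where $G^+$ and $G^c$ are the products of the noncompact and of the compact factors. The group $G^c$ is a connected Lie group. We use two standard facts.
\begin{itemize}
\item \emph{Strong approximation} \cite[Chapter II]{Ma}: if $\GG(k_v)$ is not compact, then $\GG(k)$ is dense in the group of adelic points away from $v$.
\item Every finite-dimensional unitary representation of $G^+$ is trivial. Indeed, for each factor of $G^+$, the matrix coefficients of a unitary representation without fixed vectors vanish at infinity \cite{HM}. This is impossible in nonzero finite dimension.
\end{itemize}

\subsubsection{The congruence closure}

\begin{lm}\label{closure}
Let $\Gamma$ be an arithmetic subgroup, and $K$ its closure in $\GG(\A^S)$.
\begin{enumerate}
\item $K$ is compact and open. Hence $\Gb=\GG(k)\cap K$, and $\Gamma$ has finite index in $\Gb$.
\item For every congruence subgroup $\Lambda$, we have $\Gb=\Gamma\cdot(\Gb\cap\Lambda)$.
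\item The $G^+$-fixed vectors of $L^2(\Gamma\bs G)$ are the constants.
\end{enumerate}
\end{lm}

\begin{proof}
Let $\Lambda=\GG(k)\cap K'$ be a congruence subgroup. By strong approximation it is dense in $K'$. The closure of $\Gamma\cap\Lambda$ therefore has finite index in $K'$, so it is compact and open. It also has finite index in $K$, which proves (1).

If $\lambda\in\Gb$, the open subset $\lambda(K\cap K')$ of $K$ contains some $\gamma\in\Gamma$. Then $\gamma^{-1}\lambda\in\Gb\cap\Lambda$, which proves (2).

By strong approximation, $\Gb$ has dense image in $G^c$. So does $\Gamma$, because $G^c$ is connected and $[\Gb:\Gamma]$ is finite. A $G^+$-fixed vector is thus a function on $G^c$ invariant under a dense subgroup, and is constant.
\end{proof}

\section{Relating an arithmetic group to its congruence closure}\label{link}

\begin{prop}\label{induce}
Let $\Gamma_1,\Gamma_2$ be arithmetic subgroups, and put $\Lambda_i=\Gb_i$. There are finite-dimensional unitary representations $\rho_i$ of $\Lambda_i$ and $G$-equivariant unitary isomorphisms $L^2(\Gamma_i\bs G)\simeq\HH_i$ which carry $T_\mu$ to a twisted Hecke operator attached to $\Lambda_1,\Lambda_2$ and $\mu$.
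\end{prop}

\begin{proof}
Let $V_i$ be the space of functions on $\Gamma_i\bs\Lambda_i$, with $\|v\|^2=\avg|v|^2$, and let $(\rho_i(\lambda)v)(\delta)=v(\delta\lambda)$. To $\varphi\in L^2(\Gamma_i\bs G)$ we attach the function $f_\varphi$ given by $f_\varphi(x)(\delta)=\varphi(\delta x)$. By \eqref{unfold}, this is a $G$-equivariant unitary isomorphism onto $\HH_i$.

Fix $g\in\mathcal{C}$. Put $\Sigma_g=\Gamma_2\cap g^{-1}\Gamma_1g$ and $\Delta_g=\Lambda_2\cap g^{-1}\Lambda_1g$, and define $\alpha_g:V_1\to V_2$ by
$$\langle\alpha_gv,w\rangle=\avg_{\delta\in\Sigma_g\bs\Delta_g}v(g\delta g^{-1})\,\overline{w(\delta)} .$$
The average is unchanged if $\delta$ is multiplied on the right by a fixed element of $\Delta_g$. This gives \eqref{equiv}.

Next we show that $\alpha_g$ is a contraction. Consider the two maps
$$\Sigma_g\bs\Delta_g\to\Gamma_1\bs\Lambda_1,\quad\delta\mapsto g\delta g^{-1},\qquad\qquad\Sigma_g\bs\Delta_g\to\Gamma_2\bs\Lambda_2,\quad\delta\mapsto\delta .$$
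Both $g\Lambda_2g^{-1}$ and $g^{-1}\Lambda_1g$ are congruence subgroups, so both maps are surjective by Lemma \ref{closure}(2). They are equivariant maps of transitive $\Delta_g$-sets, so each has fibres of constant size. The Cauchy--Schwarz inequality now gives $|\langle\alpha_gv,w\rangle|\le\|v\|\,\|w\|$.

Finally, \eqref{unfold} and \eqref{pairing} give
$$\int_{\Delta_g\bs G}\langle\alpha_gf_\varphi(gx),f_\psi(x)\rangle\,dx=\int_{\Delta_g\bs G}\avg_{\delta\in\Sigma_g\bs\Delta_g}\varphi(g\delta x)\overline{\psi(\delta x)}\,dx=\langle T_g\varphi,\psi\rangle .$$
Summing against $\mu$ completes the proof.
\end{proof}

\section{Norms of twisted Hecke operators}\label{norms}

Up to Section \ref{prooftwisted}, we use the notation of Section \ref{twist} and write $N=N_\mu(\Lambda_1,\Lambda_2)$.

\subsection{Two lemmas on matrices}

\begin{lm}\label{matrix}
Let $P,Q$ be positive semidefinite $n\times n$ matrices, and $C$ an $n\times n$ contraction. Then
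$$|\tr(QCP)|^2\le\tr(PQ)\,\|P\|_2\,\|Q\|_2 .$$
\end{lm}

\begin{proof}
We have $\tr(QCP)=\tr\big((Q^{1/2}CP^{1/2})(P^{1/2}Q^{1/2})\big)$. By the Cauchy--Schwarz inequality,
$$|\tr(QCP)|^2\le\|Q^{1/2}CP^{1/2}\|_2^2\ \|P^{1/2}Q^{1/2}\|_2^2 .$$
The second factor equals $\tr(PQ)$. The first equals $\tr\big((QC)^*(CP)\big)$, which is at most $\|QC\|_2\|CP\|_2\le\|Q\|_2\|P\|_2$.
\end{proof}

\begin{lm}\label{mean}
Let $P$ be a square-integrable function on a probability space, whose values are positive semidefinite $n\times n$ matrices of rank at most $d$. Suppose that $\int P^2=\frac1nI_n$. Then $P_0=\int P$ satisfies $\|P_0\|_2^2\le(d/n)^{1/2}$.
\end{lm}

\begin{proof}
For $\xi\in\C^n$ we have $\|P_0\xi\|^2\le\int\|P\xi\|^2=\|\xi\|^2/n$, so $\|P_0\|\le n^{-1/2}$. The rank condition gives $\tr P\le d^{1/2}\|P\|_2$ pointwise, and $\int\|P\|_2^2=1$. Hence $\tr P_0\le d^{1/2}$. Since $P_0$ is positive semidefinite, $\|P_0\|_2^2\le\|P_0\|\tr P_0\le(d/n)^{1/2}$.
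\end{proof}

\subsection{Orthonormal families}

The next proposition says that $T$ has only boundedly many singular values substantially larger than $N^{1/2}$.

\begin{prop}\label{key}
Let $f_1,\dots,f_n\in\HH_1$ and $h_1,\dots,h_n\in\HH_2$ be orthonormal families. Then
$$\Big|\frac1n\sum_{j=1}^n\langle Tf_j,h_j\rangle\Big|^2\le N+\frac{(d_1d_2)^{1/4}}{n^{1/2}} .$$
\end{prop}

\begin{proof}
Let $(e_j)$ be the standard basis of $\C^n$. For $x\in G$, define $A(x):\C^n\to V_1$ and $B(x):\C^n\to V_2$ by
$$A(x)e_j=n^{-1/2}f_j(x),\qquad B(x)e_j=n^{-1/2}h_j(x).$$
Put $P=(A^*A)^{1/2}$ and $Q=(B^*B)^{1/2}$.

We have $A(\lambda x)=\rho_1(\lambda)A(x)$ for $\lambda\in\Lambda_1$, and $\rho_1$ is unitary. So $P$ is an \emph{untwisted} matrix-valued function on $\Lambda_1\bs G$. Likewise $Q$ is a function on $\Lambda_2\bs G$. Their values have ranks at most $d_1$ and $d_2$ respectively, and orthonormality says that
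\begin{equation}\label{normal}
\int_{\Lambda_1\bs G}P^2=\int_{\Lambda_2\bs G}Q^2=\frac1nI_n .
\end{equation}
In particular $\int\|P\|_2^2=\int\|Q\|_2^2=1$.

Let $\mathbb{E}$ denote $\sum_g\mu(g)\int_{\Delta_g\bs G}dx$, which is an expectation. By \eqref{defT},
$$s:=\frac1n\sum_j\langle Tf_j,h_j\rangle=\mathbb{E}\,\tr\big(B(x)^*\alpha_gA(gx)\big).$$
For fixed $g$ and $x$, take polar decompositions $A(gx)=uP(gx)$ and $B(x)=wQ(x)$, where $u,w$ are partial isometries. The trace above equals $\tr\big(Q(x)\,C\,P(gx)\big)$, where $C=w^*\alpha_gu$ is a contraction. Lemma \ref{matrix} and the Cauchy--Schwarz inequality give
$$|s|^2\le\mathbb{E}\,\tr\big(P(gx)Q(x)\big)\cdot\mathbb{E}\,\big(\|P(gx)\|_2\|Q(x)\|_2\big).$$
The second factor is at most $1$, by \eqref{normal} and Cauchy--Schwarz again.

The first factor involves only the untwisted operator $T_\mu$ of the pair $(\Lambda_1,\Lambda_2)$. Write $P=P_0+P'$ and $Q=Q_0+Q'$, where $P_0,Q_0$ are the means. Since $Q$ is Hermitian, \eqref{pairing} gives
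$$\mathbb{E}\,\tr\big(P(gx)Q(x)\big)=\sum_{a,b}\langle T_\mu P_{ab},Q_{ab}\rangle=\tr(P_0Q_0)+\sum_{a,b}\langle T_\mu P'_{ab},Q'_{ab}\rangle .$$
The entries of $P'$ and $Q'$ have mean zero. The last sum is therefore bounded in absolute value by
$$N\sum_{a,b}\|P'_{ab}\|\,\|Q'_{ab}\|\le N\Big(\int\|P\|_2^2\Big)^{1/2}\Big(\int\|Q\|_2^2\Big)^{1/2}=N .$$
By Lemma \ref{mean}, $\tr(P_0Q_0)\le\|P_0\|_2\|Q_0\|_2\le(d_1d_2)^{1/4}n^{-1/2}$. The proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{twisted}}\label{prooftwisted}

Let $T^0$ be the restriction of $T$ to the orthogonal complement $\HH_1^0$ of the $H$-fixed vectors. We may assume that $T^0\ne0$. Let $T^0=U|T^0|$ be the polar decomposition, and fix $t$ with $0<t<\|T^0\|$.

The spectral subspace $W\subset\HH_1^0$ of $|T^0|$ for the interval $(t,\infty)$ is nonzero. It is stable under $H$, because $T^0$ commutes with $H$. If $W$ were finite-dimensional, then $H$ would act trivially on it, contradicting $W\subset\HH_1^0$. So $W$ contains an infinite orthonormal sequence $(f_j)$.

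The map $U$ is isometric on $W$, so the vectors $h_j=Uf_j$ are orthonormal. Moreover
$$\langle Tf_j,h_j\rangle=\big\langle|T^0|f_j,f_j\big\rangle\ge t .$$
Proposition \ref{key} gives $t^2\le N+(d_1d_2)^{1/4}n^{-1/2}$ for every $n$. Letting $n\to\infty$ and then $t\to\|T^0\|$, we obtain $\|T^0\|^2\le N$. \qed

\subsection{Proof of Theorem \ref{main}}

The space $L^2_0(\Gb_i\bs G)$ embeds isometrically in $L^2_0(\Gamma_i\bs G)$. For functions in these subspaces, the integral \eqref{pairing} is the same whether it is computed for $(\Gamma_1,\Gamma_2)$ or for $(\Gb_1,\Gb_2)$. This gives the first inequality.

By Proposition \ref{induce}, the operator $T_\mu$ of the pair $(\Gamma_1,\Gamma_2)$ is a twisted Hecke operator attached to $\Gb_1,\Gb_2$ and $\mu$. We apply Theorem \ref{twisted} with $H=G^+$. By Lemma \ref{closure}(3), the complement of the $H$-fixed vectors is $L^2_0(\Gamma_1\bs G)$. This gives the second inequality. \qed

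\subsection{Consequences}

We use the following known result (\cite[Theorem 1.1]{COU}, completed by means of \cite{Cl} in \cite[Section 3]{GMO}). In the setting of Corollary \ref{decay}, there are $C_0,\kappa_0>0$ such that
\begin{equation}\label{COUbound}
N_g(\Lambda)\le C_0\deg_\Lambda(g)^{-\kappa_0}\qquad(g\in\GG(k)).
\end{equation}

\begin{proof}[Proof of Corollary \ref{decay}]
Part (1) follows from Theorem \ref{main} and \eqref{COUbound}, with $C=C_0^{1/2}$ and $\kappa=\kappa_0/2$.

For (2), put $\varphi_0=\varphi-\int\varphi$. If $D$ is a left-invariant differential operator on $G$, then $D$ commutes with $T_g$, and $D\varphi_0\in L^2_0(\Gamma\bs G)$. Hence $\|DT_g\varphi_0\|\le N_g(\Gamma)\|D\varphi_0\|$. The Sobolev inequality in a neighbourhood of $x$ gives $|T_g\varphi_0(x)|\ll_{\Gamma,\varphi,x}N_g(\Gamma)$. We conclude by (1), since
$$\deg_\Gamma(g)=[\Gamma:\Gamma\cap g^{-1}\Lambda g]\,[\Gamma\cap g^{-1}\Lambda g:\Gamma\cap g^{-1}\Gamma g]\le\deg_\Lambda(g)\,[\Lambda:\Gamma]. \qedhere$$
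\end{proof}

\begin{proof}[Proof of Corollary \ref{modular}]
Conjugation by $g_p$ is a $\Q$-automorphism of $SL_2$, so $g_p\in\mathcal{C}$. In the spectral decomposition of $L^2_0(SL_2(\Z)\bs SL_2(\R))$, the operator $T_{g_p}$ acts by the scalars $p^{1/2}\lambda(p)/(p+1)$, where $\lambda(p)$ is a normalised Hecke eigenvalue. We have $|\lambda(p)|\le2$ for Eisenstein series and for holomorphic forms \cite{De}, and $|\lambda(p)|\le2p^{7/64}$ for Maass forms \cite{KS}. Hence $N_{g_p}(SL_2(\Z))\le2p^{-25/64}$, and Theorem \ref{main} applies.
\end{proof}

\begin{rem}
Theorem \ref{twisted} also applies when $G=H$ is the universal cover of $SL_2(\R)$ and $\Lambda_1=\Lambda_2$ is the preimage of $SL_2(\Z)$. The untwisted norm is unchanged. So the bound $\sqrt2\,p^{-25/128}$ holds, away from the $G$-fixed vectors, for twisted Hecke operators at $p$ on forms of any real weight with any finite-dimensional unitary multiplier system.
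\end{rem}

\section{Optimality of the exponent}\label{optimal}

From now on $k=\Q(i)$, $\GG=Sp_{2n}$ and $G=Sp_{2n}(\C)$. We write $\A=\C\times\A_f$ for the adeles of $k$. Fix a place $v$ above $5$, with ring of integers $\OO_v$ and uniformiser $\varpi$. Its residue field has $5$ elements. For $a\in GL_n$ put $\ell(a)=\diag(a,{}^ta^{-1})$, and set
$$a_m=\ell\big(\diag(\varpi^m,1,\dots,1)\big)\in\GG(k_v).$$

\subsection{The Weil representation}\label{weil}

We use the standard additive character of $\A/k$, which is unramified at $v$. The following facts can be found in \cite{We,MVW}.
\begin{enumerate}
\item[(a)] The group $\GG(\A)$ has a topological central extension by $\{\pm1\}$ which splits over $\GG(k)$ and does not split over $\GG(k_v)$. As $G$ is simply connected, this extension is a product $G\times M$, where $M$ is a double cover of $\GG(\A_f)$. We view $\GG(k)$ as a lattice in $G\times M$, and write $j:\GG(k)\to M$ for the projection.
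\item[(b)] The group $G\times M$ acts on the Schwartz--Bruhat space $\mathcal{S}(\A^n)$ by a representation $\omega$, the tensor product of local unitary representations. The central element $-1$ acts by $-1$, and every vector has an open stabiliser in $M$. A lift of $\ell(a)$ sends $\phi$ to $\xi\mapsto\varepsilon|\det a|^{1/2}\phi(\xi a)$, with $|\varepsilon|=1$.
\item[(c)] The linear form $\phi\mapsto\sum_{\xi\in k^n}\phi(\xi)$ is invariant under $\GG(k)$.
\item[(d)] The group $\GG(\OO_v)$ lifts to a subgroup $\widetilde K_v$ of $M$. The space of $\widetilde K_v$-fixed vectors in $\mathcal{S}(k_v^n)$ is spanned by the characteristic function $\phi_v$ of $\OO_v^n$. Lifts of elements supported at disjoint sets of places commute.
\end{enumerate}

\subsection{A noncongruence subgroup of index two}

\begin{lm}\label{dense}
The group $j(\GG(k))$ is dense in $M$.
\end{lm}

\begin{proof}
Let $M'$ be its closure. The image of $M'$ in $\GG(\A_f)$ is closed, because the covering map is proper, and it is dense by strong approximation. So $M'$ surjects onto $\GG(\A_f)$. If $-1\notin M'$, then $M'$ splits the extension, contradicting (a). Hence $M'=M$.
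\end{proof}

Choose a nonnegative factorisable function $\phi\in\mathcal{S}(\A^n)$, with component $\phi_v$ at $v$ and with $\phi(0)>0$. In the preimage of the finite adelic points away from $v$, choose a compact open subgroup $\widetilde K^v$ which fixes $\phi$. Then $\widetilde K=\widetilde K_v\widetilde K^v$ is a compact open subgroup of $M$ fixing $\phi$, so it does not contain $-1$. Let $K$ be its image in $\GG(\A_f)$, and set
$$\Gamma=j^{-1}(\widetilde K),\qquad\Lambda=\GG(k)\cap K .$$
By Lemma \ref{dense}, the group $\Gamma$ has index $2$ in $\Lambda$ and is dense in $K$. Thus $\Gb=\Lambda$.

Let $\widetilde a_m\in M$ be a lift of $a_m$. By Lemma \ref{dense} again, we can choose $g_m\in\GG(k)$ such that
$$j(g_m)^{-1}\in\widetilde K\,\widetilde a_m\widetilde K .$$

\subsection{An eigenfunction with large eigenvalue}

Define $\Theta(y)=\sum_{\xi\in k^n}(\omega(y)\phi)(\xi)$. By (c), this is a continuous function on $\GG(k)\bs(G\times M)$. It is right $\widetilde K$-invariant, and $\Theta(1)>0$. It is square-integrable, as we check in Appendix \ref{L2}. It changes sign under the central element $-1$, so its integral is zero.

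Let $R$ denote right translation, and $e_{\widetilde K}$ the operator of averaging over $\widetilde K$.

\begin{prop}\label{eigen}
We have $e_{\widetilde K}R(\widetilde a_m)\Theta=c_m\Theta$, where $|c_m|=5^{-m/2}$.
\end{prop}

\begin{proof}
The vector $\omega(\widetilde a_m)\phi$ differs from $\phi$ only in its component at $v$, so it is fixed by $\widetilde K^v$. By (d), averaging over $\widetilde K_v$ projects this component orthogonally onto $\C\phi_v$. Hence $e_{\widetilde K}\,\omega(\widetilde a_m)\phi=c_m\phi$, where
$$c_m=\langle\omega(\widetilde a_m)\phi_v,\phi_v\rangle/\|\phi_v\|^2 .$$
By (b), the function $\omega(\widetilde a_m)\phi_v$ is $\varepsilon\,5^{-m/2}$ times the characteristic function of $\varpi^{-m}\OO_v\times\OO_v^{n-1}$. This set contains $\OO_v^n$, so $|c_m|=5^{-m/2}$. The map $\phi\mapsto\Theta$ is linear and equivariant, and the result follows.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}

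Apply Lemma \ref{adelic} of Appendix \ref{dictionary} to $M$ and $\widetilde K$. It identifies $T_{g_m}$ on $L^2(\Gamma\bs G)$ with $e_{\widetilde K}R(\widetilde a_m)e_{\widetilde K}$, and $\Theta$ with a nonzero element of $L^2_0(\Gamma\bs G)$. Part (1) now follows from Proposition \ref{eigen}.

Now apply the same lemma to $\GG(\A_f)$ and $K$. It identifies $T_{g_m}$ on $L^2_0(\Lambda\bs G)$ with $e_KR(a_m)e_K$ on the $K$-fixed vectors of $L^2_0(\GG(k)\bs\GG(\A))$. By strong approximation, this representation has no nonzero $\GG(k_v)$-fixed vector. Also $K$ contains $\GG(\OO_v)$.

We use Oh's bound \cite[Theorem 1.1]{Oh}, applied to the long root $2\varepsilon_1$. It states that, for $n\ge2$, there is a constant $C$ with the following property. If $\pi$ is a unitary representation of $Sp_{2n}(k_v)$ without nonzero fixed vectors, and $\xi,\eta$ are $Sp_{2n}(\OO_v)$-fixed unit vectors, then
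$$|\langle\pi(a_m)\xi,\eta\rangle|\le C(1+m)\,5^{-m}\qquad(m\ge0).$$
This gives part (2).

Finally, take $n\ge2$. An inequality $N_g(\Gamma)\le C'N_g(\Gb)^\beta$, valid for all $g$, would give $5^{-m/2}\ll m^\beta5^{-\beta m}$. This forces $\beta\le1/2$. \qed

\subsection{Is the square root needed for the modular group?}

Theorem \ref{sharp} relies on the splitting of the metaplectic cover at a complex place. Over $\Q$, the theta series lives on the double cover of $SL_2(\R)$ and does not define a function on any $\Gamma\bs SL_2(\R)$. Consider the supremum of $N_{g_p}(\Gamma)$ over all $\Gamma$ with $\Gb=SL_2(\Z)$. Theorem \ref{main} bounds it by $\sqrt2\,p^{-1/4}$ under the Ramanujan conjecture. We do not know whether it is in fact $p^{-1/2+o(1)}$, as it should be for $SL_2(\Z)$ itself.

\appendix

\section{Adelic form of the Hecke operators}\label{dictionary}

\begin{lm}\label{adelic}
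Let $M$ be a totally disconnected group, and $j:\GG(k)\to M$ a homomorphism with dense image which makes $\GG(k)$ a lattice in $G\times M$. Let $K$ be a compact open subgroup of $M$, and put $\Gamma=j^{-1}(K)$. Then $\Phi\mapsto\Phi(\cdot,1)$ is a unitary isomorphism
$$L^2\big(\GG(k)\bs(G\times M)\big)^K\simeq L^2(\Gamma\bs G)$$
which preserves integrals. For $g\in\GG(k)$, it carries $e_KR(j(g)^{-1})e_K$ to $T_g$.
\end{lm}

\begin{proof}
By density, $M=j(\GG(k))K$. So $x\mapsto(x,1)$ induces a $G$-equivariant homeomorphism from $\Gamma\bs G$ onto $\GG(k)\bs(G\times M)/K$, and the invariant probability measures correspond. This proves the first assertion.

Put $\varphi=\Phi(\cdot,1)$. For $\gamma\in\Gamma$, the left invariance of $\Phi$ gives
$$\varphi(g\gamma x)=\Phi\big(x,j(\gamma)^{-1}j(g)^{-1}\big)=\big(R(j(\gamma)^{-1})R(j(g)^{-1})\Phi\big)(x,1).$$
The vector $R(j(g)^{-1})\Phi$ is fixed by $K_g=K\cap j(g)^{-1}Kj(g)$. The group $j(\Gamma)$ is dense in $K$, and $j^{-1}(K_g)=\Gamma\cap g^{-1}\Gamma g$. So, as $\gamma$ runs over $(\Gamma\cap g^{-1}\Gamma g)\bs\Gamma$, the element $j(\gamma)^{-1}$ runs exactly once over $K/K_g$. Averaging over $\gamma$ gives the second assertion.
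\end{proof}

\section{Square-integrability of the theta series}\label{L2}

The function $|\Theta|$ descends to $\GG(k)\bs\GG(\A)$. By reduction theory, it is enough to integrate $|\Theta|^2$ over a Siegel set. Elements of a Siegel set have the form $\ell(t)y$. Here $y$ lies in a fixed compact subset of $\GG(\A)$, and $t=\diag(t_1,\dots,t_n)$ has positive real entries, placed at the archimedean place, all bounded below by a fixed $c>0$. In the $t$-variable, Haar measure on the Siegel set is bounded by a multiple of
$$\prod_{r=1}^n|t_r|_\C^{-2(n-r+1)}\,d^\times t_r ,$$
where $|\cdot|_\C$ is the square of the usual absolute value.

As $y$ ranges over a compact subset of $G\times M$, the functions $|\omega(y)\phi|$ are dominated by a single nonnegative $\phi_1\in\mathcal{S}(\A^n)$ \cite[no.~41]{We}. By fact (b) of Section \ref{weil},
$$|\Theta(\ell(t)y)|\le\prod_r|t_r|_\C^{1/2}\sum_{\xi\in k^n}\phi_1(\xi t).$$
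The sum runs over a fixed lattice in $\C^n$, and it is bounded for $t_1,\dots,t_n\ge c$. Therefore
$$\int|\Theta|^2\ll\prod_{r=1}^n\int_c^\infty|t_r|_\C^{\,1-2(n-r+1)}\,d^\times t_r .$$
Each exponent is at most $-1$, so the product is finite.

\end{document}
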